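\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\sL}{\mathscr L}
\newcommand{\sE}{\mathscr E}
\newcommand{\sP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tm}{T_{\min}}

\title[On the minimal time of null-controllability]{On the minimal time of null-controllability\\ for the Heisenberg and Grushin heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

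\begin{document}

\begin{abstract}
We determine, up to borderline cases, from which open sets and in what time the subelliptic heat equation on a compact three-dimensional Heisenberg manifold is null-controllable. The answer is a maximum principle for holomorphic functions. When the control region consists of whole fibres, the minimal time equals the maximum of the torsion function of the uncontrolled part of the base. The same method applies to the Grushin equation on a bounded cylinder. There we show that the known obstruction, a horizontal segment avoiding the control region, is the only one. The main step is a reduction of observability to the lowest Landau level, valid for control regions without any symmetry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
The usual heat equation on a compact manifold can be driven to zero in any positive time by a source supported in any non-empty open set \cite{FI96,LR95}. This fails already for the simplest subelliptic operators, and one would like to know which geometric condition takes its place.

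For the Grushin operator $-\partial_x^2-x^2\partial_y^2$, Beauchard, Cannarsa and Guglielmi \cite{BCG14} discovered that control from a vertical strip at distance $a>0$ from the line $x=0$ requires a positive time. Its value $a^2/2$ was found in \cite{BMM15,BDE20}. Koenig \cite{K17} proved that no time is long enough if the control region misses a horizontal strip. The closest results on general regions are due to Duprez and Koenig \cite{DK20} and to Dard\'e, Koenig and Royer \cite{DKR23}. They bound the minimal time from above when the region contains a path crossing the domain in the $y$ direction, and from below when it avoids a horizontal segment. These bounds agree for many regions, but not for all. For a region that meets every horizontal line and contains no such path, it was to our knowledge open whether null-controllability holds in any time.

Less is known for the Heisenberg sub-Laplacian. Beauchard and Cannarsa \cite{BC17} worked on a slab, with product control regions invariant in the central variable, and showed that the minimal time is positive and finite. It was computed in \cite{BDE20} for observation from a face of the slab, where the variables separate. For general regions of a compact manifold, Laurent and L\'eautaud \cite{LL22} estimated the cost of approximate controllability. We know of no value of the minimal time in a geometry where the variables do not separate, and of no criterion covering non-invariant regions.

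In this paper we give such a criterion for both operators. Our starting point comes from magnetic shape optimization. Lotoreichik and Morin \cite{LM25}, building on \cite{HS17,BLRS21}, write the low-energy states in a strong magnetic field $B$ as $e^{B\varphi}$ times an almost holomorphic function, where $\varphi$ is the torsion function of the domain. A spectral problem is thereby reduced to the single number $\max\varphi$. Now the $k$-th Fourier mode of the Heisenberg sub-Laplacian is a magnetic Laplacian with field strength $|k|$. A state in its lowest Landau level decays like $e^{-|k|T}$, and the representation above suggests that it can hide from the control region by a factor $e^{-|k|\max\varphi}$. This predicts the minimal time $\max\varphi$. We prove the prediction, and we reach arbitrary regions by using the holomorphic representation for all $k$ at once.

\subsection{Statement of the results}
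Let $\sL\ge0$ be a self-adjoint operator in $L^2(M)$, and let $\omega\subset M$ be open and non-empty. The equation $(\partial_t+\sL)f=\mathbf 1_\omega u$ is \emph{null-controllable in time $T$} if, for every $f(0)\in L^2(M)$, some $u\in L^2((0,T)\times\omega)$ gives $f(T)=0$. By duality \cite[Section 2.3]{C07}, this is equivalent to the observability inequality
\begin{equation}\label{eq.obs}
\|f(T)\|\le C\|f\|_{L^2((0,T)\times\omega)}\qquad\text{for all } f(t)=e^{-t\sL}f(0).
\end{equation}
Here and below $\|\cdot\|$ is the norm of $L^2(M)$. We write $\Tm(\omega)\in[0,\infty]$ for the infimum of such times.

\begin{problem}
For the Heisenberg and Grushin operators, express $\Tm(\omega)$ in terms of the geometry of an arbitrary open set $\omega$.
\end{problem}

We begin with the Heisenberg group $\mathbb H=\C\times\R$, with the law
\[(z,s)(z',s')=\big(z+z',\,s+s'+\tfrac12\operatorname{Im}(z\overline{z'})\big).\]
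Let $\Gamma$ be a discrete cocompact subgroup. After a dilation, we may assume that it meets the centre in $\{0\}\times2\pi\Z$. Then $M=\Gamma\backslash\mathbb H$ is a circle bundle $\mathsf p\colon M\to\Sigma$ over a flat torus $\Sigma$ of area $2\pi d$, with $d$ a positive integer. Writing $z=x+iy$, we consider
\[
\sL=-X^2-Y^2,\qquad X=\partial_x+\tfrac y2\partial_s,\qquad Y=\partial_y-\tfrac x2\partial_s .
\]
Let $\sP$ be the space of finite sums
\begin{equation}\label{eq.P}
g(t,z,s)=\sum_{k\ge0}F_k(z)\,e^{ik\sigma},\qquad \sigma=s+i\big(t+\tfrac14|z|^2\big),
\end{equation}
where the $F_k$ are entire and each term is $\Gamma$-invariant. These are holomorphic functions of $(z,\sigma)$, they form an algebra, and they solve the heat equation on $M$. For a compact set $K\subset M$, let $\tau(K)\in[0,\infty]$ be the infimum of all $T>0$ such that
\begin{equation}\label{eq.hull}
\max_{\{T\}\times M}|g|\le\max_{[0,T]\times K}|g|\qquad\text{for all }g\in\sP .
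\end{equation}
In other words, $\{T\}\times M$ must lie in the polynomial hull of $[0,T]\times K$. For an open set $\omega$, let $\tau(\omega)$ be the infimum of $\tau(K)$ over its compact subsets.

\begin{theorem}\label{thm.1}
For every non-empty open subset $\omega$ of the Heisenberg manifold $M$,
\[\tau(\overline\omega)\le\Tm(\omega)\le\tau(\omega).\]
\end{theorem}

The two bounds differ only in borderline situations. Indeed, let $\omega_r$ be the open $r$-neighbourhood of any non-empty set. Then $\tau(\omega_{r'})\le\tau(\overline{\omega_r})\le\tau(\omega_r)$ for $r<r'$, so the bounds coincide for all but countably many $r$.

For regions made of whole fibres, the hull can be computed. The \emph{torsion function} $\varphi^G$ of an open set $G\subset\Sigma$ solves $-\Delta\varphi^G=1$ in $G$ and vanishes outside $G$. We denote its maximum by $\varphi^G_{\rm m}$.

\begin{theorem}\label{thm.2}
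Let $\omega_0\subset\Sigma$ be a non-empty open set with finitely many connected components, and let $G=\Sigma\setminus\overline{\omega_0}$. Then
\[\Tm\big(\mathsf p^{-1}(\omega_0)\big)=\varphi^G_{\rm m}.\]
\end{theorem}

An uncontrolled disk of radius $R$ thus costs the time $R^2/4$, whereas a band of half-width $R$ costs $R^2/2$. In particular, the minimal time is not a function of the largest distance to the control region. If $G$ is isometric to a bounded planar set, then \cite[Lemma 4]{LM25} gives
\[\Tm\le\frac{|G|}{4\pi}-c\,|G|\,\alpha(G)^3,\]
where $\alpha$ is the Fraenkel asymmetry and $c>0$ is universal. Among such sets of given area, the disk is the slowest to control.

Theorem \ref{thm.1} also shows that two mirror-image regions can behave in opposite ways. Take $d=1$. The function $F_1$ in \eqref{eq.P} is then unique up to a factor and has one simple zero $z_0$ per period. Consider the closed helices $\gamma_r^\pm=\{(z_0+re^{iv},\pm v):v\in\R\}\subset M$.

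\begin{corollary}\label{cor.helix}
Let $r>0$ be small. Then $\Tm(\omega)<\infty$ for every open neighbourhood $\omega$ of $\gamma^+_r$, while $\Tm(\omega)=\infty$ for every sufficiently thin open neighbourhood $\omega$ of $\gamma_r^-$.
\end{corollary}

Our last result concerns the Grushin operator $\sL=-\partial_x^2-x^2\partial_y^2$ on $M=(-1,1)\times\T$, where $\T=\R/2\pi\Z$, with Dirichlet conditions at $x=\pm1$. For a set $E\subset\overline M$ we put
\[a(E)=\sup_{y\in\T}\ \inf\{|x|:(x,y)\in E\}.\]

\begin{theorem}\label{thm.3}
If the open set $\omega\subset(-1,1)\times\T$ meets every horizontal line $(-1,1)\times\{y\}$, then
\[\tfrac12a(\overline\omega)^2\le\Tm(\omega)\le\tfrac12a(\omega)^2 .\]
\end{theorem}

The upper bound is the new part, and the lower bound is essentially that of \cite{DK20}. If $\overline\omega$ misses a horizontal line, then $\Tm(\omega)=\infty$ by \cite{K17}, so the picture is complete up to borderline cases. For example, let $I_1,I_2$ be open arcs that cover $\T$, neither of them dense. The union of the disjoint rectangles $(\frac14,\frac12)\times I_1$ and $(-\frac34,-\frac12)\times I_2$ contains no path around the cylinder, and yet $\Tm=\frac18$.

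We do not decide what happens at $T=\Tm$, nor where $\Tm$ lies when the two bounds in Theorem \ref{thm.1} or \ref{thm.3} differ. The Heisenberg slab with Dirichlet walls studied in \cite{BC17} is not covered either.

\medskip
Three tools enter the proofs.
\begin{itemize}
\item The lowest Landau level consists of holomorphic functions, whose size is governed by the torsion function (Proposition \ref{prop.torsion}). This is the idea we take from \cite{LM25}. For the Grushin equation, holomorphic functions of one variable were used in \cite{K17,DK20,DKR23} to disprove observability. Here they also serve to prove it.
\item The Landau levels lie on the rays $\lambda=(2j+1)|k|$ of the joint spectrum. Finitely many of them can therefore be separated by \emph{differential} operators, which preserve the locality of the observation (Lemma \ref{lem.low}). This is a two-variable relative of the moment method \cite{FR71}.
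\item On high Landau levels, dissipation outweighs the cost of this separation. We exploit this through an iteration in the manner of Lebeau and Robbiano \cite{LR95}, written in the direct form of Miller \cite{M10}, in which the level index takes the role of the energy (Proposition \ref{prop.main}).
\end{itemize}
Section \ref{sec.torsion} deals with the lowest Landau level and the torsion function, and Section \ref{sec.reduction} contains the iteration. Theorems \ref{thm.1} and \ref{thm.2} and Corollary \ref{cor.helix} are proved in Section \ref{sec.heis}, and Theorem \ref{thm.3} in Section \ref{sec.grushin}. A standard estimate on Hermite functions is deferred to the appendix.

\section{On the lowest Landau level and the torsion function}\label{sec.torsion}

In this section $M$ is the Heisenberg manifold. Put $D=-i\partial_s$ and $Z=X+iY=2\partial_{\bar z}-\frac i2z\partial_s$. From $[X,Y]=-\partial_s$ we obtain
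\begin{equation}\label{eq.ladder}
\sL=Z^*Z+D,\qquad \sL Z=Z(\sL-2D).
\end{equation}
We recall the joint spectrum of $\sL$ and $D$, see \cite{F04}. One has an orthogonal decomposition
\begin{equation}\label{eq.dec}
L^2(M)=\bigoplus_{j\ge0,\ k\in\Z}\sE_{j,k},\qquad D=k\ \text{ and }\ \sL=\lambda_{j,k}\ \text{ on }\sE_{j,k}.
\end{equation}
For $k\ne0$ we have $\lambda_{j,k}=(2j+1)|k|$ and $\dim\sE_{j,k}=|k|d$. For $k=0$, the numbers $\lambda_{j,0}$ are the distinct eigenvalues of the Laplacian on $\Sigma$, in increasing order. Complex conjugation exchanges $\sE_{j,k}$ and $\sE_{j,-k}$. By \eqref{eq.ladder}, for $k>0$ and $u\in\sE_{j,k}$,
\begin{equation}\label{eq.lower}
Z^ju\in\sE_{0,k},\qquad \|Z^ju\|^2=j!\,(2k)^j\|u\|^2 .
\end{equation}

For $k\ge0$, the space $\sE_{0,k}$ is the kernel of $Z$ on the $k$-th mode. It consists of the $\Gamma$-invariant functions $u=F(z)e^{iks-k|z|^2/4}$ with $F$ entire. Hence $\sP$ is the space of finite sums $\sum_{k\ge0}e^{-kt}g_k$ with $g_k\in\sE_{0,k}$, and it is invariant under translations in time. If $u\in\sE_{0,k}$ is non-zero, then $|u|$ is a function on $\Sigma$ and
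\begin{equation}\label{eq.zeros}
\Delta\log|u|=2\pi\sum_i\delta_{a_i}-k ,
\end{equation}
where the $a_i$ are its zeros. Integration over $\Sigma$ shows that there are exactly $kd$ of them.

\begin{lemma}\label{lem.torsion}
Let $K_0\subset\Sigma$ be a non-empty finite union of closed disks, and let $\varphi$ be the torsion function of $\Sigma\setminus K_0$. Then, for all $T>\max\varphi$ and $g\in\sP$,
\[\max_{\{T\}\times M}|g|\le\max_{\{0\}\times\mathsf p^{-1}(K_0)}|g| .\]
\end{lemma}

\begin{proof}
Suppose that $|g|\le1$ on $\{0\}\times\mathsf p^{-1}(K_0)$. Taking Fourier coefficients along the fibres gives $|g_k|\le1$ on $K_0$. By \eqref{eq.zeros}, the function $\log|g_k|-k\varphi$ is subharmonic outside $K_0$. It is non-positive on $K_0$, and so $|g_k|\le e^{k\varphi}$ on $\Sigma$. Therefore
\[|g(T,\cdot)|\le\sum_{k\ge0}e^{-k(T-\max\varphi)}=:C_T .\]
We apply this bound to $g^m\in\sP$, take the $m$-th root and let $m\to\infty$.
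\end{proof}

The torsion function gives the exact answer for the hull problem.

\begin{proposition}\label{prop.torsion}
Let $\omega_0$ and $G$ be as in Theorem \ref{thm.2}, and let $\omega=\mathsf p^{-1}(\omega_0)$. Then $\tau(\omega)=\tau(\overline\omega)=\varphi^G_{\rm m}$.
\end{proposition}

\begin{proof}
A planar set that is thin at a point misses arbitrarily small circles around it \cite[Section 5.4]{R95}. Since $\omega_0$ has finitely many components, it is non-thin at every point of $\overline{\omega_0}$. Thus all boundary points of $G$ are regular, and $\varphi=\varphi^G$ is continuous on $\Sigma$. It is non-negative and vanishes outside $G$, so $\Delta\varphi\ge-1$ on $\Sigma$. As $\tau(\overline\omega)\le\tau(\omega)$, two inequalities remain to be proved.

We first show that $\tau(\omega)\le\varphi^G_{\rm m}$. Let $K_n$ be finite unions of closed disks increasing to $\omega_0$. The torsion functions $\varphi_n$ of $\Sigma\setminus K_n$ decrease to an upper semicontinuous function $\varphi_\infty\ge0$ with $\Delta\varphi_\infty\ge-1$. This function vanishes on $\omega_0$, hence on $\overline{\omega_0}$ by non-thinness. The maximum principle in $G$ gives $\varphi_\infty\le\varphi$. Since the sequence is decreasing and $\Sigma$ is compact, $\max\varphi_n\to\max\varphi_\infty$. Lemma \ref{lem.torsion} now yields the claim.

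Next we show that $\tau(\overline\omega)\ge\varphi^G_{\rm m}$. The measure $\mu=\Delta\varphi+1$ is positive and has mass $2\pi d$. For each $k$, choose $kd-1$ points $a_{k,i}\in\Sigma$ in such a way that $\frac{2\pi}k\sum_i\delta_{a_{k,i}}\to\mu$ weakly. Since $\dim\sE_{0,k}=kd$, some non-zero $g_k\in\sE_{0,k}$ vanishes at these points, counted with multiplicity. It has exactly one more zero. Normalize $g_k$ so that $w_k=\frac1k\log|g_k|$ has the same mean as $\varphi$.

By \eqref{eq.zeros}, the measures $\Delta w_k$ are bounded and converge weakly to $\Delta\varphi$. Hence $w_k\to\varphi$ in $L^1(\Sigma)$, and so $\liminf_k\max_\Sigma w_k\ge\varphi^G_{\rm m}$. On the other hand, $w_k+|z|^2/4$ is locally subharmonic, and Hartogs' lemma \cite[Theorem 3.2.13]{H94} gives $\limsup_k\max_{\overline{\omega_0}}w_k\le0$. If $T<\varphi^G_{\rm m}$ and $k$ is large, then $g=e^{-kt}g_k$ violates \eqref{eq.hull} with $K=\overline\omega$.
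\end{proof}

\section{Reduction to the low Landau levels}\label{sec.reduction}

This section applies to both operators. In the Grushin case we set $D=-i\partial_y$. We let $\lambda_{j,k}$, $j\ge0$, be the Dirichlet eigenvalues of $-\partial_x^2+k^2x^2$ on $(-1,1)$, with real normalized eigenfunctions $v_{j,k}$. Then \eqref{eq.dec} holds with $\sE_{j,k}=\C\, v_{j,k}(x)e^{iky}$. In both cases,
\begin{equation}\label{eq.ev}
(2j+1)|k|\le\lambda_{j,k}\le C\big((j+1)^2+k^2\big).
\end{equation}
For the Grushin operator, this follows by comparison with the harmonic oscillator on $\R$ and with $-\partial_x^2+k^2$ on $(-1,1)$. We write $\rho_h=e^{ihD}$ for the rotation by the angle $h$.

We use one external estimate, the spectral inequality \cite{JL99,BM23}. Consider a second-order elliptic operator in divergence form with smooth coefficients on a compact connected manifold, with Dirichlet conditions if there is a boundary. For every non-empty open set $\omega_1$ there is a $C$ such that
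\begin{equation}\label{eq.spectral}
\|u\|\le Ce^{C\mu}\|u\|_{L^2(\omega_1)}
\end{equation}
for all sums $u$ of eigenfunctions with eigenvalues at most $\mu^2$. We apply it to $\sL+D^2$, which is elliptic in both cases and equals $\lambda_{j,k}+k^2$ on $\sE_{j,k}$.

A \emph{finite solution} is a finite sum $f(t)=\sum e^{-\lambda_{j,k}t}f_{j,k}$ with $f_{j,k}\in\sE_{j,k}$. By density, it suffices to prove \eqref{eq.obs} for such solutions. For a set $\mathcal S$ of indices, $f_{\mathcal S}$ denotes the corresponding partial sum. Given an integer $J\ge2$, we split the indices into
\[
\cA_J=\{j<J,\ |k|>J^2\},\qquad \cC_J=\{j\ge J,\ \lambda_{j,k}>J^3\},
\]
and the complement $\cB_J$ of $\cA_J\cup\cC_J$. By \eqref{eq.ev},
\begin{equation}\label{eq.B}
|k|\le J^2\quad\text{and}\quad\lambda_{j,k}+k^2\le CJ^4\qquad\text{on }\cB_J .
\end{equation}
From now on, $C$ denotes constants that may change from line to line but do not depend on $J$ or $f$.

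\begin{proposition}\label{prop.main}
Let $\theta>0$, and let $\omega_1$ be a non-empty open set with compact closure in $\omega$. Assume that, for all large $J$,
\begin{itemize}
\item[\rm(a)] $\lambda_{j,k}-(2j+1)|k|\le e^{-\theta|k|}$ for $(j,k)\in\cA_J$;
\item[\rm(b)] every finite solution with $f=f_{\cA_J}$ satisfies
\[\|e^{-\theta|D|}f(0)\|\le e^{CJ\log J}\|f\|_{L^2((0,\theta)\times\omega_1)} .\]
\end{itemize}
Then \eqref{eq.obs} holds for every $T>\theta$.
\end{proposition}

\begin{proof}
Fix $r\in(0,1]$ such that rotations by angles of modulus at most $r$ map $\omega_1$ into $\omega$. Let $f$ be a finite solution, and put $\mathcal O=\|f\|_{L^2((0,T)\times\omega)}$. We let $J$ run over large powers of two and define
\[
\delta=J^{-1/2},\qquad t_J=3\sum_{m\ge1}(2^mJ)^{-1/2},\qquad b_J=e^{-J^{5/2}}\|f_{\cC_J}(t_J)\| .
\]
Note that $t_{J/2}=t_J+3\delta$. We take $J$ so large that $t_J+4\delta+\theta<T$ and $\sqrt J\ge\theta$. Set $t'=t_J+\delta$. Since $\lambda_{j,k}>J^3$ on $\cC_J$,
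\begin{equation}\label{eq.C}
\|f_{\cC_J}(t)\|\le b_J\qquad\text{for }t\ge t' .
\end{equation}

\smallskip
\emph{Step 1: the modes in $\cA_J$.}
Let $N=2J^2+1$ and $h_0=r/N$. For $h\in(0,h_0)$, consider the operator
\[Q_h=\prod_{|m|\le J^2}(\rho_h-e^{imh}).\]
It acts on the $k$-th mode as the number $q_h(k)=\prod_m(e^{ikh}-e^{imh})$, so it annihilates $f_{\cB_J}$. It is also a linear combination of rotations by angles in $[0,r]$, with coefficients whose moduli add up to at most $2^N$. We apply (b) to $Q_hf_{\cA_J}=Q_hf-Q_hf_{\cC_J}$, starting at time $t'$. Together with \eqref{eq.C}, this gives
\begin{equation}\label{eq.Qh}
\|e^{-\theta|D|}Q_hf_{\cA_J}(t')\|\le e^{CJ\log J}2^N(\mathcal O+b_J).
\end{equation}
To remove $Q_h$, we use the elementary bound
\[\frac1a\int_0^a\log|e^{iv}-1|\dd v\ge\log\min(a,1)-2,\qquad a>0.\]
For $a\le1$ it follows from $|e^{iv}-1|\ge v/2$. For $a\ge1$ it holds because the integral equals $-\sum_{n\ge1}n^{-2}\sin na$. By Jensen's inequality, we obtain for all $|k|>J^2$
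\[\frac1{h_0}\int_0^{h_0}|q_h(k)|^2\dd h\ge(e^{-2}h_0)^{2N}.\]
Averaging the square of \eqref{eq.Qh} over $h$, we conclude that
\begin{equation}\label{eq.A}
\|e^{-\theta|D|}f_{\cA_J}(t')\|\le e^{CJ^2\log J}(\mathcal O+b_J).
\end{equation}

\smallskip
\emph{Step 2: the modes in $\cB_J\cap\cC_{J/2}$.}
Fix a function $\chi\ge0$ of integral one, supported in $[0,1]$, with the Gevrey bounds $|\chi^{(m)}|\le C^{m+1}(m!)^2$. Let $\varepsilon=J^{-5}$ and $\chi_\varepsilon=\varepsilon^{-1}\chi(\cdot/\varepsilon)$, and define
\begin{gather*}
\kappa(v,h)=\prod_{0\le n<J/2}\big(\partial_v^2+(2n+1)^2\partial_h^2\big)\big[\chi_\varepsilon(v)\chi_\varepsilon(h)\big],\\
\mathsf Mf(t)=\iint\kappa(v,h)\,\rho_hf(t+v)\dd v\dd h .
\end{gather*}
The differential operator has order $J$, so $\|\kappa\|_1\le e^{CJ\log J}$. Integrating by parts, we see that $\mathsf M$ multiplies the component $(j,k)$ by $m(\lambda_{j,k},k)$, where
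\begin{align*}
m(\lambda,k)&=\iint\kappa(v,h)\, e^{-\lambda v+ikh}\dd v\dd h\\
&=\prod_{0\le n<J/2}\big(\lambda^2-(2n+1)^2k^2\big)\int\chi(v)e^{-\varepsilon\lambda v}\dd v\int\chi(h)e^{i\varepsilon kh}\dd h .
\end{align*}
The first expression shows that $|m|$ and $|\partial_\lambda m|$ are at most $\|\kappa\|_1$ for $\lambda\ge0$. The second shows that $|m|\ge\frac14$ on $\cB_J\cap\cC_{J/2}$. Indeed, both integrals have modulus at least $\frac12$ by \eqref{eq.B}. Each factor of the product is at least one, by \eqref{eq.ev} if $k\ne0$ and because $\lambda_{j,0}>(J/2)^3$ if $k=0$.

Let $I=(t'+\delta,t'+2\delta)$, whose right end point is $t_{J/2}$. We claim that
\begin{equation}\label{eq.MA}
\|\mathsf Mf_{\cA_J}(t)\|\le\|\kappa\|_1\,\|e^{-\theta|D|}f_{\cA_J}(t')\|\qquad\text{for }t\in I .
\end{equation}
For $j<J/2$, the multiplier vanishes at $\lambda=(2j+1)|k|$, and (a) gives $|m(\lambda_{j,k},k)|\le\|\kappa\|_1e^{-\theta|k|}$. For $j\ge J/2$, we use instead
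\begin{equation}\label{eq.diss}
e^{-\lambda_{j,k}\delta}\le e^{-\sqrt J|k|}\le e^{-\theta|k|}.
\end{equation}
This proves \eqref{eq.MA}.

By \eqref{eq.B}, the spectral inequality applies to $\mathsf Mf_{\cB_J}(t)$ with $\mu=CJ^2$. Therefore
\begin{align*}
\sqrt\delta\,\|f_{\cB_J\cap\cC_{J/2}}(t_{J/2})\|&\le4\|\mathsf Mf_{\cB_J}\|_{L^2(I\times M)}\\
&\le e^{CJ^2}\|\mathsf Mf-\mathsf Mf_{\cA_J}-\mathsf Mf_{\cC_J}\|_{L^2(I\times\omega_1)} .
\end{align*}
Since $\varepsilon\le\min(r,\delta)$, we have $\|\mathsf Mf\|_{L^2(I\times\omega_1)}\le\|\kappa\|_1\mathcal O$. The other two terms are bounded by \eqref{eq.MA}, \eqref{eq.A} and \eqref{eq.C}. We arrive at
\begin{equation}\label{eq.BC}
\|f_{\cB_J\cap\cC_{J/2}}(t_{J/2})\|\le e^{CJ^2\log J}(\mathcal O+b_J).
\end{equation}

\smallskip
\emph{Step 3: iteration.}
Every index in $\cC_{J/2}$ belongs to $\cC_J$, to $\cB_J\cap\cC_{J/2}$, or to $\cA_J\cap\{j\ge J/2\}$. At time $t_{J/2}$, these three parts are controlled by \eqref{eq.C}, by \eqref{eq.BC}, and by \eqref{eq.A} with \eqref{eq.diss}, respectively. Hence there is a $J_0$, independent of $f$, such that
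\[
b_{J/2}\le e^{-(J/2)^{5/2}+CJ^2\log J}(\mathcal O+b_J)\le\tfrac12(\mathcal O+b_J)\qquad\text{for }J\ge J_0 .
\]
Since $f$ is a finite solution, $b_J=0$ for large $J$. By downward induction, $b_{J_0}\le\mathcal O$.

Now fix $J=J_0$. By \eqref{eq.C}, \eqref{eq.A} and $\lambda_{j,k}\ge|k|$,
\[\|f_{\cA_J}(t)\|+\|f_{\cC_J}(t)\|\le C\mathcal O\qquad\text{for }t\ge t'+\theta .\]
As $t'+\theta<T$, a last application of \eqref{eq.spectral} gives
\[\|f_{\cB_J}(T)\|\le C\|f_{\cB_J}\|_{L^2((t'+\theta,T)\times\omega_1)}\le C\mathcal O .\]
Adding the three parts, we get \eqref{eq.obs}.
\end{proof}

\section{The heat equation on Heisenberg manifolds}\label{sec.heis}

On the Heisenberg manifold, condition (a) holds trivially. We deduce (b) from the hull condition.

\begin{lemma}\label{lem.low}
Let $K$ be a compact subset of an open set $\omega_1\subset M$, and let $\theta>\tau(K)$. Then every finite solution whose components satisfy $j<J$ and $k\neq0$ obeys
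\[\|e^{-\theta|D|}f(0)\|\le e^{CJ\log J}\|f\|_{L^2((0,\theta)\times\omega_1)} .\]
\end{lemma}

\begin{proof}
Fix $j<J$ and put $\ell=2j+1$. The operator
\[P=(\sL+\ell D)\prod_{0\le n<J,\ n\ne j}\big(\sL^2-(2n+1)^2D^2\big)\]
multiplies the components of level $j$ with $k>0$ by non-zero integers. It annihilates all other components of $f$. By \eqref{eq.lower}, the function $g(t)=Z^jPf(t/\ell)$ belongs to $\sP$, and
\begin{equation}\label{eq.g1}
\sum_{k>0}e^{-2\theta k}\|f_{j,k}\|^2\le\|g(\theta)\|^2 .
\end{equation}
Choose $T_1<\theta$ for which \eqref{eq.hull} holds, and let $\eta=(\theta-T_1)/2$. Applying \eqref{eq.hull} to $g(\eta+\cdot)$, we find
\begin{equation}\label{eq.g2}
\|g(\theta)\|\le\|g(\eta+T_1)\|\le C\max_{[\eta,\theta-\eta]\times K}|g| .
\end{equation}

It remains to bound $g$ at a point $(t_0,p_0)\in[\eta,\theta-\eta]\times K$. We lift all functions to $\mathbb H$ and make a left translation that moves $p_0$ to the origin. This preserves $Z$, $D$, $\sL$ and the measure. The function $g$ is annihilated by $Z$ and by $\partial_t+D$. It is therefore holomorphic in the coordinates $z$ and $\sigma=s+i(t-t_0+|z|^2/4)$, which preserve the Lebesgue measure. The mean value property gives
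\[g(t_0,p_0)=\int g\,\psi,\qquad \psi=\chi_1(|z|)\chi_1(|\sigma|),\]
where $\chi_1$ is a cut-off function that is constant near zero and normalized so that $\int\psi=1$. We choose $\chi_1$ with the Gevrey bounds used above. We also take its support so small, independently of $(t_0,p_0)$, that the support of $\psi$ projects injectively into $(0,\theta)\times\omega_1$.

On the function $\tilde f(t)=f(t/\ell)$, the operator $\sL$ acts as $-\ell\partial_t$. Thus $g=\mathcal D\tilde f$, where $\mathcal D$ is a product of at most $3J$ divergence-free complex vector fields with affine coefficients of size $O(J)$. Let $\mathcal D^\top$ be its transpose. By the Leibniz rule, $\mathcal D^\top\psi$ is a sum of at most $(CJ)^{3J}$ terms. Each of them is a derivative of $\psi$ of order at most $3J$, times a coefficient bounded by $(CJ)^{3J}$. Hence $|\mathcal D^\top\psi|\le e^{CJ\log J}$, and
\begin{equation}\label{eq.g3}
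|g(t_0,p_0)|=\Big|\int\tilde f\ \mathcal D^\top\psi\Big|\le e^{CJ\log J}\|f\|_{L^2((0,\theta)\times\omega_1)} .
\end{equation}
Combining \eqref{eq.g1}--\eqref{eq.g3} bounds the components of level $j$ with $k>0$. For $k<0$ we apply the same argument to $\overline f$. Summation over $j<J$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.1}]
Let $T>\tau(\omega)$. Choose a compact set $K\subset\omega$, a number $\theta\in(\tau(K),T)$, and a non-empty open set $\omega_1\supset K$ with closure in $\omega$. Lemma \ref{lem.low} and Proposition \ref{prop.main} give \eqref{eq.obs}. Thus $\Tm(\omega)\le\tau(\omega)$.

Conversely, assume that \eqref{eq.obs} holds, and let $g\in\sP$. Every power $g^m$ belongs to $\sP$ and so solves the heat equation. Consequently,
\[\|g(T)\|_{L^{2m}(M)}\le C^{1/m}\max_{[0,T]\times\overline\omega}|g| .\]
Letting $m\to\infty$, we obtain \eqref{eq.hull} with $K=\overline\omega$. Thus $\tau(\overline\omega)\le T$.
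\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.2}]
By Proposition \ref{prop.torsion}, both bounds in Theorem \ref{thm.1} equal $\varphi^G_{\rm m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.helix}]
Let $\omega$ be a neighbourhood of $\gamma_r^+$. For small $\eta\in(0,r)$, it contains the compact set
\[K=\{(b+re^{iv},v):|b-z_0|\le\eta,\ v\in\R\}.\]
Every $g\in\sP$ is an entire function $\mathcal F(z,\zeta)$ of $z$ and $\zeta=e^{i\sigma}$. Consider the analytic disks
\[(z,\zeta)=(b+r\xi,\,c\xi),\qquad|\xi|\le1,\]
with $|b-z_0|\le\eta$ and a small fixed $c>0$. Their boundaries lie in $[0,T_0]\times K$ for some $T_0$. Their union contains the set $\{|z-z_0|\le\eta/2,\ |\zeta|\le c\eta/(2r)\}$. This set in turn contains $\{t_0\}\times\mathsf p^{-1}(K_0)$, where $K_0$ is a closed disk around $z_0$ and $t_0$ is large. By the maximum principle,
\[\max_{\{t_0\}\times\mathsf p^{-1}(K_0)}|g|\le\max_{[0,T_0]\times K}|g| .\]
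Lemma \ref{lem.torsion}, applied to $g(t_0+\cdot)$, shows that $\tau(K)<\infty$. Hence $\Tm(\omega)<\infty$.

For the other helix, take $u=F_1(z)e^{is-|z|^2/4}\in\sE_{0,1}$ with $F_1'(z_0)=1$. On $\gamma_r^-$ we have $F_1(z)e^{is}=r+O(r^2)$. So, for small $r$, we have $\operatorname{Re}u\ge0$ on the closure of any thin neighbourhood $\omega$ of $\gamma_r^-$. The function $\exp(-e^{-t}u)$ is a uniform limit of elements of $\sP$ for $t\ge0$. Its modulus is at most one on $[0,T]\times\overline\omega$, but exceeds one somewhere on $\{T\}\times M$, since $\operatorname{Re}u$ changes sign. Thus \eqref{eq.hull} fails for $K=\overline\omega$ and every $T$, and $\Tm(\omega)=\infty$.
\end{proof}

\section{The Grushin equation with Dirichlet boundary conditions}\label{sec.grushin}

On $M=(-1,1)\times\T$, the eigenvalues no longer lie exactly on the rays. We compare them with those on $\R\times\T$. For $k\ne0$, let $e_{j,k}$ be the normalized Hermite eigenfunctions of $-\partial_x^2+k^2x^2$ on $\R$, with eigenvalues $(2j+1)|k|$. The following lemma is proved in the appendix.

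\begin{lemma}\label{lem.hermite}
For every $\beta\in(0,\frac12)$ there is a $k_0\ge1$ such that, with a suitable choice of the signs of $v_{j,k}$,
\[\big|\lambda_{j,k}-(2j+1)|k|\big|+\|v_{j,k}-e_{j,k}\|_{L^2(-1,1)}\le e^{-\beta|k|}\]
whenever $|k|\ge k_0$ and $j\le\sqrt{|k|}$.
\end{lemma}

We also need the analogue of Lemma \ref{lem.low} on the infinite cylinder.

\begin{lemma}\label{lem.model}
Let $K$ be a compact subset of an open set $\omega_1\subset M$, and let $\theta>\frac12a(K)^2$. Then every finite sum $f=\sum_{j<J,\,k\ne0}c_{j,k}e^{-(2j+1)|k|t}e_{j,k}(x)e^{iky}$ satisfies
\[\Big(\sum e^{-2\theta|k|}|c_{j,k}|^2\Big)^{1/2}\le e^{CJ\log J}\|f\|_{L^2((0,\theta)\times\omega_1)} .\]
\end{lemma}

\begin{proof}
We follow the proof of Lemma \ref{lem.low}, now with $Z=\partial_x+xD$ and with norms taken on $\R\times\T$. The relations \eqref{eq.ladder} and \eqref{eq.lower} remain true. So \eqref{eq.g1} holds for $g(t)=Z^jPf(t/\ell)$, and this function has the form
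\[g=F(e^{i\sigma}),\qquad \sigma=y+i\big(t+\tfrac12x^2\big),\]
where $F(\xi)=\sum_{k>0}\gamma_k\xi^k$ is a polynomial.

Fix $t_*\in(\frac12a(K)^2,\theta)$. For each $y$ there is a point $(x,y)\in K$ with $|x|\le a(K)$. At the time $t=t_*-x^2/2$ we then have $e^{i\sigma}=e^{-t_*+iy}$. These times lie in $[\eta,\theta-\eta]$ for some $\eta>0$ independent of $y$. Hence
\begin{align*}
\|g(\theta)\|^2=2\pi\sum_{k>0}\sqrt{\pi/k}\,|\gamma_k|^2e^{-2k\theta}&\le C\max_{|\xi|=e^{-t_*}}|F(\xi)|^2\\
&\le C\max_{[\eta,\theta-\eta]\times K}|g|^2 ,
\end{align*}
which replaces \eqref{eq.g2}.

Finally, the coordinates $(x,\sigma)$ preserve the measure, and $g$ is a holomorphic function of $\sigma$ alone. The mean value formula at a point $(x_0,\sigma_0)$ therefore holds with $\psi=\chi_1(|x-x_0|)\chi_1(|\sigma-\sigma_0|)$, normalized by $\int\psi=1$. The Gevrey bounds are uniform in that point, so the same integration by parts gives \eqref{eq.g3}. We conclude as before.
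\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.3}]
We start with the upper bound. Let $T>\frac12a(\omega)^2$. For each $y$, there are a point $x_y$ with $|x_y|<\min(1,\sqrt{2T})$ and a closed arc $I_y$ centred at $y$ such that $\{x_y\}\times I_y\subset\omega$. Finitely many of these arcs cover $\T$. The corresponding segments form a compact set $K\subset\omega$ with $a(K)<\min(1,\sqrt{2T})$. In particular, $a(\omega)<1$. Choose an open set $\omega_1\supset K$ with compact closure in $\omega$, and numbers $\theta,\beta$ with
\[\tfrac12a(K)^2<\theta<\beta<\min\big(T,\tfrac12\big).\]

We check the assumptions of Proposition \ref{prop.main}. On $\cA_J$ we have $j<\sqrt{|k|}$, so Lemma \ref{lem.hermite} gives (a) for large $J$. To prove (b), let
\[
f=\sum_{\cA_J}c_{j,k}e^{-\lambda_{j,k}t}v_{j,k}e^{iky},\qquad
f^0=\sum_{\cA_J}c_{j,k}e^{-(2j+1)|k|t}e_{j,k}e^{iky},
\]
and put $S^2=\sum e^{-2\theta|k|}|c_{j,k}|^2$. We use Lemma \ref{lem.hermite}, orthogonality in $k$ and the Cauchy--Schwarz inequality in $j$. For $0\le t\le\theta$, they give
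\[\|f(t)-f^0(t)\|^2\le CJ\sum_{\cA_J}e^{-2\beta|k|}|c_{j,k}|^2\le CJe^{-2(\beta-\theta)J^2}S^2 .\]
Applying Lemma \ref{lem.model} to $f^0$, we obtain
\[S\le e^{CJ\log J}\Big(\|f\|_{L^2((0,\theta)\times\omega_1)}+e^{-(\beta-\theta)J^2}S\Big).\]
For large $J$ the last term can be absorbed into the left-hand side, and (b) follows. Thus \eqref{eq.obs} holds in time $T$.

The lower bound is the argument of \cite{K17,DK20}, which we include to cover our boundary conditions. Let $0<T<\frac12a(\overline\omega)^2$, and choose $b<a(\overline\omega)$ and numbers
\[T<\beta_0<\beta_1<\beta<\tfrac12b^2 .\]
There are $y_0$ and $\eta>0$ such that $\overline\omega$ does not meet $[-b,b]\times[y_0-\eta,y_0+\eta]$. On $[0,T]\times\omega$, the variable $\xi=e^{iy-t-x^2/2}$ therefore takes its values in
\[E=\{|\xi|\le1,\ |\arg(\xi e^{-iy_0})|\ge\eta\}\cup\{|\xi|\le e^{-\beta_1}\}.\]
This compact set is star-shaped and does not contain $\xi_0=e^{-\beta_0+iy_0}$. By Runge's theorem, there is a polynomial $p$ with $|p|\le1$ on $E$ and $|p(\xi_0)|>1$. With $k_0$ from Lemma \ref{lem.hermite}, write $F(\xi)=\xi^{k_0}p(\xi)^m=\sum\gamma_k\xi^k$. Cauchy's estimate gives $|\gamma_k|\le e^{\beta_1k}$. The solution
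\[f=\sum_k\gamma_k(\pi/k)^{1/4}e^{-\lambda_{0,k}t}v_{0,k}(x)e^{iky}\]
differs from $F(\xi)$ by at most $C\sum_ke^{-(\beta-\beta_1)k}$ in $L^2((0,T)\times M)$. So the right-hand side of \eqref{eq.obs} is bounded uniformly in $m$. However, since $\beta_0>T$, the Cauchy--Schwarz inequality gives
\[|F(\xi_0)|^2\le C\sum_kk^{-1/2}|\gamma_k|^2e^{-2kT}\le C\|f(T)\|^2 ,\]
and $|F(\xi_0)|\to\infty$ as $m\to\infty$. Hence \eqref{eq.obs} fails.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem.hermite}}

We may assume that $k>0$. Choose $\beta'$ and $b<1$ with $\beta<\beta'<b^2/2$. The three-term recurrence shows that the normalized Hermite functions satisfy
\[|e_{j,1}(u)|\le(2+2|u|)^je^{-u^2/2}.\]
Moreover, $e_{j,1}'=\sqrt{2j}\,e_{j-1,1}-ue_{j,1}$ and $e_{j,k}(x)=k^{1/4}e_{j,1}(\sqrt k\,x)$. For $j\le\sqrt k$ and large $k$, it follows that
\[\|e_{j,k}\|_{H^1(\{|x|>b\})}\le e^{-\beta'k}.\]
Let $\chi\in C_c^\infty(-1,1)$ be equal to one on $[-b,b]$, and put $u_j=\chi e_{j,k}$. In the norm of $L^2(-1,1)$ we have
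\[\|u_j\|=1+O(e^{-\beta'k}),\qquad\big\|\big(-\partial_x^2+k^2x^2-(2j+1)k\big)u_j\big\|\le Ce^{-\beta'k}.\]
So there is a Dirichlet eigenvalue within distance $Ce^{-\beta'k}$ of $(2j+1)k$ for each $j\le\sqrt k$. These eigenvalues are distinct, whence $\lambda_{j,k}\le(2j+1)k+Ce^{-\beta'k}$ in this range. With the lower bound in \eqref{eq.ev}, this proves the estimate on the eigenvalues. It also shows that $|\lambda_{n,k}-(2j+1)k|\ge k$ for all $n\ne j$. By the spectral theorem, the component of $u_j$ orthogonal to $v_{j,k}$ has norm $O(e^{-\beta'k})$. For a suitable sign of $v_{j,k}$ we get $\|v_{j,k}-e_{j,k}\|\le Ce^{-\beta'k}$. Since $\beta'>\beta$, the lemma follows for large $k$. \qed

\end{document}
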